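# Global weak solutions for miscible displacement without diffusion and for the Muskat problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the advection of a concentration by a Darcy velocity that depends on this concentration through the viscosity and the density. The model has injection and production wells, but no diffusion, dispersion or surface tension. We prove that a global weak solution with values in $[0,1]$ exists for every measurable initial concentration, in every dimension $d\ge2$ and for every viscosity ratio. In particular, the two-dimensional Muskat problem has a global two-phase weak solution for every measurable initial configuration. The proof stabilises the equation by a small lacunary flux, shows that the stabilised solution is continuous at almost every point where this flux acts, and then removes the flux by convex integration.

## 1 Introduction

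The subject of this paper is the existence of a concentration $u$, a velocity $v$ and a pressure $P$ such that, in $\Omega_T=\Omega\times(0,T)$,

$$
\begin{aligned}
&\partial_tu+\operatorname{div}(uv)+uq^P=fq^I,\qquad u(\cdot,0)=u_{\rm ini},\\
&\mu(u)v=-\nabla P+u\gamma,\qquad \operatorname{div}v=q:=q^I-q^P,\qquad v\cdot n=0\text{ on }\partial\Omega .
\end{aligned}\tag{1}
$$

The data satisfy the following hypotheses, referred to as (2).

- **(2a)** $\Omega\subset\mathbb R^d$ is a bounded connected Lipschitz open set, $d\ge2$ and $T>0$.
- **(2b)** $u_{\rm ini}:\Omega\to[0,1]$ is measurable.
- **(2c)** $q^I,q^P\in L^\infty(\Omega)$ are non-negative with equal integrals, and $f:\Omega\to[0,1]$. These three functions are locally constant on an open set $\Omega'\subset\Omega$ of full measure.
- **(2d)** $\gamma\in\mathbb R^d$ and $\mu(k)=\mu_0+ak$, with $\mu_0>0$, $\mu_1:=\mu_0+a>0$ and $(a,\gamma)\ne(0,0)$.

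For $\gamma=0$, (1) describes the displacement of oil by a solvent, and non-affine viscosity laws are then also covered (Corollary 2.2). For $a=0$ and without wells, it is the incompressible porous media equation. When $u$ only takes the values $0$ and $1$, it is the Muskat problem.

For $z=(u,v,m)\in\mathbb R\times\mathbb R^d\times\mathbb R^d$, set $E(z)=\mu_0v+am-\gamma u$. Consider the following linear problem for $z\in L^2(\Omega_T)$:

$$
\begin{aligned}
&E(z)=-\nabla P\ \text{ for some }P\in L^2(0,T;H^1(\Omega)),\\
&\textstyle\int_\Omega (v\cdot\nabla\psi+q\psi)=0\ \text{ for a.e. }t\text{ and all }\psi\in H^1(\Omega),\\
&\textstyle\int_{\Omega_T}\big(u\partial_t\varphi+m\cdot\nabla\varphi+(fq^I-uq^P)\varphi\big)+\int_\Omega u_{\rm ini}\varphi(\cdot,0)=0\ \text{ for all }\varphi\in C_c^\infty(\mathbb R^d\times[0,T)).
\end{aligned}\tag{3}
$$

A *weak solution* of (1) is a pair $(u,v)$ such that $0\le u\le1$ and $(u,v,uv)$ solves (3).

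Droniou, Eymard, Gallouët and Herbin [9] analyse the first equation of (1) for a given Lipschitz velocity. They add a vanishing stabilisation, and deduce strong convergence from an energy equality. For the coupled problem, weak solutions are known to exist in the presence of diffusion or dispersion [13, 5, 10]. A one-dimensional compressible analogue is treated in [11].

Without diffusion, the global results that we know require special data: for instance, stable interfaces of slope less than one [6], or smooth data on the torus, with $a=0$ and no control of the range of $u$ [15]. Convex integration [8, 7, 22, 18] turns a sufficiently regular *subsolution* into solutions. Such subsolutions have been built from flat interfaces [22, 18] and, for $a=0$ and short times, from regular ones [3, 4]. To our knowledge, existence for general data was open, even for $a=0$.

The natural approach is to add $-\nu\Delta u$ and to let $\nu\to0$. Fingering may then destroy compactness, and the weak limit of $uv$ is not identified. Convex integration cannot repair this defect directly, because a weak limit is merely measurable and leaves no room for perturbations.

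We therefore add to $uv$ a flux that does not vanish with $\nu$, but is compatible with the subsolution condition. Otto's relaxation [20] adds a multiple of $u(1-u)$. Our flux is instead a lacunary series in $u$, with components along and across the flow. The main features of the analysis are the following.

1. No regularity, smallness or stability condition is imposed on the initial concentration, and the viscosity ratio is arbitrary.
2. Entropies in resonance with one mode of the series control the divergence and the curl of the truncated flow. This gives strong compactness although $v$ has no derivative.
3. A De Giorgi iteration gives continuity almost everywhere in the mixing zone. Convex integration can thus be applied to a subsolution obtained by compactness.

The regularising effect of non-linear fluxes is classical [17]. Our use of De Giorgi's method is inspired by [2, 21].

Section 2 states the main result and contains the convex integration step. Section 3 introduces the stabilised problem, and Section 4 passes to the limit $\nu\to0$. Partial continuity is proved in Section 5, and the proof is completed in Section 6.

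Below, $C$ denotes constants independent of $\nu$. We use the Calderón–Zygmund estimates, and Meyers' theorem [19, 14]: for bounded uniformly elliptic coefficients there is $p>2$ such that the gradient estimate for $\operatorname{div}(A\nabla w+e)=g$ holds in $L^p$, both in the interior and for the Neumann problem on $\Omega$.

## 2 The continuous problem

**Theorem 2.1 (Global existence).** *Under Hypotheses (2), Problem (1) has a weak solution such that $v\in L^\infty(0,T;L^2(\Omega)^d)$ and*
$$u(1-u)(av-\gamma)=0\quad\text{a.e. in }\Omega_T .$$

**Corollary 2.2 (General viscosity laws, Muskat problem).**

1. *If $\gamma=0$, Problem (1) has a weak solution for every viscosity law $\mu:[0,1]\to(0,\infty)$ with $\mu(0)\ne\mu(1)$.*
2. *Let $\gamma\ne0$. If $a=0$, or if $d=2$ and $q^I=q^P=0$, the solution of Theorem 2.1 satisfies $u\in\{0,1\}$ a.e.*

*Proof.* For the first item, apply the theorem to the affine law with the same end values. Wherever $v\ne0$ we have $u\in\{0,1\}$, so both laws give the same $\mu(u)v$.

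The second item is immediate if $a=0$. In the other case, $H=\mu(u)(av-\gamma)=-a\nabla P-\mu_0\gamma$ is a gradient, and $\operatorname{div}(H/\mu(u))=0$. It is not identically zero, since $\int_\Omega v=0$. In the plane, the gradient of a non-constant solution of such an equation is non-zero a.e. [1, Chapters 5 and 16]. ∎

Since $u$ is weakly continuous in time, solutions can be concatenated. Hence $T=\infty$ is allowed, as are well rates that are piecewise constant in time.

We now describe subsolutions. For $0<u<1$, define the phase velocities $v_1=m/u$ and $v_0=(v-m)/(1-u)$, and set
$$Q(v_1,v_0)=(v_1-v_0)\cdot(\mu_1v_1-\mu_0v_0-\gamma),\qquad \mathcal U=\{z:\ 0<u<1,\ Q(v_1,v_0)<0\}.$$
This relaxation is due to Székelyhidi [22] for $a=0$ and to Mengual [18] for $d=2$. Direct computations give

$$Q=w\cdot b+(\mu_1-au)|w|^2,\quad\text{where } w=\frac{m-uv}{u(1-u)}\text{ and } b=av-\gamma,\tag{4}$$

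$$\mu_1\frac{|m|^2}{u}+\mu_0\frac{|v-m|^2}{1-u}-\gamma\cdot m-v\cdot E(z)=u(1-u)Q.\tag{5}$$

Let $\mathcal D=\Delta-\nabla\operatorname{div}$. For $y=(u,v,m)$ on $\Omega'\times(0,T)$, define
$$\mathcal Py=\big(\Delta u,\ \mu_0^{-1}\mathcal D(\gamma u-am),\ \mathcal Dm-\nabla(\partial_t+q^P)u\big).$$
Then $E(\mathcal Py)=-\nabla(\gamma\cdot\nabla u+a(\partial_t+q^P)u)$, and $\mathcal Py$ satisfies the other two equations of (3) with zero data. Adding $\mathcal Py$ therefore preserves (3), provided that $y$ has compact support and that $y$ and $\partial_tu$ have bounded space derivatives of all orders. Moreover,

$$\Delta y-\mathcal Py=\big(0,\ \nabla\operatorname{div}v+\mu_0^{-1}\mathcal DE(y),\ \nabla(\partial_tu+q^Pu+\operatorname{div}m)\big).\tag{6}$$

The next lemma follows the Baire category method of [8, 22].

**Lemma 2.3 (From subsolutions to solutions).** *Let $z$ solve (3) with $0\le u\le1$, and let $O\subset\Omega'\times(0,T)$ be open. Assume that $m=uv$ a.e. outside $O$, and that the restriction of $z$ to a subset of $O$ of full measure is continuous with values in $\mathcal U$. Then there is a weak solution, with $v\in L^\infty(0,T;L^2)$, that coincides with $z$ outside $O$ and satisfies $u\in\{0,1\}$ a.e. in $O$.*

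*Proof.* **Step 1: admissible oscillations.** Let $z_0\in\mathcal U$ have concentration $u$ and phase velocities $(v_1,v_0)$. Let $(\bar v_1,\bar v_0)$ be a nearest point of $\{Q=0\}$, and set $\bar z=(1,\bar v_1-\bar v_0,\bar v_1)$. The phase velocities of $z_0+\sigma\bar z$ are
$$v_1+\frac{\sigma}{u+\sigma}(\bar v_1-v_1),\qquad v_0-\frac{\sigma}{1-u-\sigma}(\bar v_0-v_0).$$
For $|\sigma|\le\sigma_0:=u(1-u)/3$, both fractions have modulus at most $\frac12$. Hence $z_0+\sigma\bar z\in\mathcal U$.

Since $(\bar v_1-\bar v_0)\cdot E(\bar z)=0$ and $d\ge2$, there is a unit vector $\xi$ orthogonal to $\bar v_1-\bar v_0$ with $E(\bar z)\in\mathbb R\xi$. Let $y_n=-n^{-2}\sigma_0\bar z\sin(n\xi\cdot(x-t\bar v_1))$. By (6), for any cutoff $\chi$,
$$\mathcal P(\chi y_n)=\chi\sigma_0\bar z\sin(n\xi\cdot(x-t\bar v_1))+O(1/n).$$

**Step 2: Baire's argument.** Let $X_0$ be the set of functions $z+\mathcal Py$, with $y\in C_c^\infty(O)$, that belong to $\mathcal U$ a.e. in $O$. For such functions the left-hand side of (5) is non-positive a.e., with $0/0=0$. Also $\int_\Omega v\cdot E=\int_\Omega qP\le C\|E\|_{L^2}$. Consequently,

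$$\int_\Omega\Big(\frac{|m|^2}{u}+\frac{|v-m|^2}{1-u}\Big)\le C\quad\text{for a.e. }t.\tag{7}$$

The weak closure $X$ of $X_0$ in $L^2$ is thus compact and metrisable. The functional $I=\int_Ou(1-u)$ is upper semicontinuous on $X$, so it has a continuity point $z^*$.

Take $\tilde z\in X_0$. By Vitali's theorem, we can add the waves of Step 1 on finitely many small disjoint balls that fill most of $O$. This gives $z_n\in X_0$ with $z_n\rightharpoonup\tilde z$ and
$$\liminf\|u_n-\tilde u\|_{L^2}^2\ge c\int_O\tilde u^2(1-\tilde u)^2,$$
where $c>0$ is universal. Hence $\limsup I(z_n)\le I(\tilde z)-cI(\tilde z)^2/|\Omega_T|$. Letting $\tilde z\rightharpoonup z^*$, a diagonal argument gives $I(z^*)=0$.

Finally, (7) yields $\int_{\{u^*=0\}}|\tilde m|\le C(\int_{\{u^*=0\}}\tilde u)^{1/2}\to0$. So $m^*=0$ where $u^*=0$, and likewise $m^*=v^*$ where $u^*=1$. ∎

## 3 The stabilised problem

Let $g(k)=k(1-k)$ and $\lambda_n=2^{2^n}$. Split the integers $n\ge1$ into residue classes modulo $1+d(d-1)/2$. Label one class $0$, and the others by the pairs $i<j$ in $\{1,\dots,d\}$. For a label $\iota$, let $w_\iota(k)=\sum2^{-n}\cos(\lambda_nk)$, summed over the corresponding class. For $\delta>0$, define a scalar function $F$ and a skew-symmetric matrix function $J$ on $[0,1]$ by
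$$F=\delta g\,(2+w_0),\qquad J_{ij}=\delta g\,w_{ij}\quad(i<j).$$
The vector $\Theta(k)=(1,k,F(k),J(k))$ satisfies

$$|\Theta(k)-\Theta(k')|\le C/|\log h|\quad\text{if }|k-k'|\le h\le\tfrac12.\tag{8}$$

We replace the relation $m=uv$ by

$$m=uv+R,\qquad R=-F(u)b+J(u)H,\qquad b=av-\gamma,\qquad H=aE(z)-\mu_0\gamma.\tag{9}$$

Under the first two equations of (3), $H$ is a gradient and $\operatorname{div}b=aq$. One checks that $H=\mu(u)b+a^2R$. For small $\delta$, (9) therefore gives

$$b=\mathbb A(u)H,\qquad v=\mathbb A(u)E+\zeta(u),\qquad \mathbb A=(\mu-a^2F)^{-1}(\mathrm{Id}-a^2J),\tag{10}$$

where $\zeta$ is continuous and $\mathbb A$ is uniformly elliptic. Conversely, $u$ and $E$ determine through (10) a state satisfying (9).

We have $|R|\le C\delta g(u)|b|$ and $b\cdot JH=a^2b\cdot JR$. By (4), we can thus fix $\delta$ once and for all so small that

$$Q\le-\tfrac\delta2|b|^2\quad\text{for every state satisfying (9) with }0<u<1.\tag{11}$$

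Compactness will be proved for $W=\Theta(u)\otimes H$, which has $H$ and $uH$ among its components. Given two states, the second marked with a prime, set
$$\mathsf e=|\Theta(u')-\Theta(u)|\min(|H|,|H'|).$$
Let $\tilde A$ be the value of $\mathbb A$ at the state with the larger $|H|$. Then

$$|W'-W|\le C|H'-H|+\mathsf e,\qquad |b'-b-\tilde A(H'-H)|\le C\mathsf e.\tag{12}$$

If the two states are the values at two times of a solution of the first two equations of (3), then $\int_\Omega(b'-b)\cdot(H'-H)=0$. It follows that

$$\|W'-W\|_{L^2(\Omega)}\le C\|\mathsf e\|_{L^2(\Omega)}.\tag{13}$$

For $\eta=\eta(k,t)$ of class $C^2$, write $\eta',\eta''$ for the derivatives in $k$. Given $k_0\in[0,1]$ and $G=F$ or $J$, let $G_\eta=G\eta'-\int_{k_0}^kG\eta''$.

**Lemma 3.1 (Viscous solutions, entropy identity).** *For $\nu\in(0,1]$, there is $z$ satisfying (9), with $u\in L^2(0,T;H^1)$ and $0\le u\le1$, that solves (3) with $m$ replaced by $m-\nu\nabla u$ in the last equation. The fields $v$ and $H$ are bounded in $L^\infty(0,T;L^p(\Omega))$ uniformly in $\nu$. In the sense of distributions in $\Omega_T$,*

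$$\partial_t[\eta(u)]+\operatorname{div}\big(\eta(u)v-F_\eta(u)b+J_\eta(u)H+\eta'(u)\Xi\big)=S_\eta(u)-\int\eta''(k)\,\mathcal M(\cdot,{\rm d}k),\tag{14}$$

*where $\Xi=-\nu\nabla u$, $\mathcal M=\nu|\nabla u|^2\,{\rm d}x\,{\rm d}t\,\delta_u({\rm d}k)$, and*
$$S_\eta=\partial_t\eta+(f-k)q^I\eta'+q\eta+aq\int_{k_0}^kF\eta''.$$

*Proof.* Given $\tilde u\in L^2(\Omega_T)$, let $\hat u$ be its truncation to $[0,1]$. Solve the Neumann problem for $P$ given by (10) with $\hat u$, and define $m$ by (9). Then solve
$$\partial_tu+\operatorname{div}(m-\nu\nabla u)=fq^I-\hat uq^P$$
with zero boundary flux and initial datum $u_{\rm ini}$. The map $\tilde u\mapsto u$ is continuous on $L^2(\Omega_T)$, and its range is bounded in $L^2(0,T;H^1)\cap H^1(0,T;(H^1)')$. Schauder's theorem gives a fixed point.

We have $m=v$ where $u\ge1$, and $m=0$ where $u\le0$. Testing with $(u-1)^+$ and $\min(u,0)$ gives $0\le u\le1$. The $L^p$ bound is Meyers' estimate.

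To get (14), test with $\eta'(u)\varphi$. The term $\eta''\nabla u\cdot R$ is integrated by means of the identities
$$b\cdot\nabla N=\operatorname{div}(Nb)-aqN,\qquad \sum_{i,j}\partial_iN_{ij}H_j=\operatorname{div}(NH).$$
The first holds for scalar $N\in H^1$. The second holds for skew-symmetric $N\in H^1$, because $H$ is a gradient. ∎

## 4 Convergence analysis

Let $z_\nu$ be given by Lemma 3.1. Along a subsequence, $z_\nu\rightharpoonup z=(u,v,m)$ in $L^2$, and $u_\nu$ generates a Young measure $\mathcal Y$ (an entropy process, in the terminology of [12]). For the limit, $\Phi(u)$ will mean $\int\Phi\,{\rm d}\mathcal Y$, for every bounded Borel function $\Phi$.

**Theorem 4.1 (Convergence of the viscous solutions).** *Along a further subsequence, $W_\nu\to W$ in $L^2(\Omega_T)$, and $\mathcal Y$ is a Dirac mass a.e. on $\{H\ne0\}$. The limit satisfies (3), (9), and (14) with $\Xi=0$ and a locally finite measure $\mathcal M\ge0$. Moreover:*

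1. *There is $\mathcal G\in L^1(\Omega_T)$ such that, for $\xi,\xi'$ close enough and outside a null set,*
$$|W(\xi)-W(\xi')|\le\big|\log|\xi-\xi'|\big|^{-1/2}(\mathcal G(\xi)+\mathcal G(\xi')).\tag{15}$$
2. *There is a set $\mathcal T\subset(0,T)$ of full measure on which $t\mapsto H(t)$ is strongly continuous and $t\mapsto z(t)$ is weakly continuous in $L^2(\Omega)$.*

The proof relies on two lemmas. They only use (8)–(10), (14), and the facts that $H$ is a gradient and $\operatorname{div}b$ is bounded. They will therefore also apply to the limit and to its rescalings.

In both lemmas, $\phi$ is a smooth space-time cutoff with values in $[0,1]$ and support $K$. We write $\langle Y\rangle_\tau(t)=\frac1\tau\int_0^\tau Y(t+\sigma)\,{\rm d}\sigma$, and we fix $s=2d/(2d-1)$.

**Lemma 4.2 (Resonance).** *Let $\tau,h\in(0,\frac18)$, and let $I$ be a closed interval, possibly empty. Let $\Psi\in C^2([0,1];[0,1])$ vanish on $I$ and be constant on $[0,h]$ and on $[1-h,1]$. Let $M\ge1$ bound $\|\phi\|_{C^1}$ and $\|\Psi\|_{C^2}$, and set $B=1_K1_{I^c}(u)(1+|v|+|H|+|\Xi|)$. Then*
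$$\langle\phi\Psi(u)W\rangle_\tau=\mathcal I\kappa+\mathcal R\langle e_1+e_2\rangle_\tau .$$
*Here $\mathcal I$ and $\mathcal R$ are fixed linear combinations of the operators $\partial_i\Delta^{-1}$ and $\partial_i\partial_j\Delta^{-1}$ on $\mathbb R^d$, respectively. The term $\kappa$ is a time-integrable family of measures, of total mass $\|\kappa\|$, and*
$$\|\kappa\|\le \frac{CM^2}{h^3}\big(|\log\tau|\,\mathcal M(K\times I^c)+\|B\|_{L^1}\big),\qquad |e_1|\le\frac{C\phi\Psi(u)|H|}{|\log h|},\qquad |e_2|\le \frac{CM\tau}{h^3}B .$$

*Proof.* Write $\operatorname{curl}_{ij}Y=\partial_iY_j-\partial_jY_i$, so that $\Delta Y_j=\partial_j\operatorname{div}Y+\sum_i\partial_i\operatorname{curl}_{ij}Y$. It suffices to write the divergence and the curl of each component in the form $\kappa+\operatorname{div}\langle e_1+e_2\rangle_\tau$. Since $H=(\mu-a^2F)b+a^2JH$, we only have to treat
$$\operatorname{div}\langle\phi(\Psi G)(u)b\rangle_\tau\quad\text{and}\quad\operatorname{curl}_{ij}\langle\phi(\Psi G)(u)H\rangle_\tau,$$
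for bounded functions $G$ with the modulus (8).

Let $G^h$ be the mollification at width $h$ of $G(\min(\max(k,2h),1-2h))$. Replacing $G$ by $G^h$ produces $e_1$. Choose $k_0$, in $I$ if $I\ne\emptyset$, and set $\Phi=\Psi G^h-(\Psi G^h)(k_0)$. The subtracted constant vanishes if $I\ne\emptyset$, and otherwise only contributes to $\kappa$. The function $\psi=\Phi'/g$ satisfies $\|\psi\|_{C^1}\le CMh^{-3}$.

Consider the divergence. Let $n$ be the least integer of class $0$ with $\lambda_n\ge\tau^{-2}$. Then $2^n\le C|\log\tau|$ and $2^n/\lambda_n\le C\tau$. Define $\eta$ by
$$\eta''=-2^{n+1}\delta^{-1}\psi\cos(\lambda_nk),\qquad \eta(k_0)=\eta'(k_0)=0 .$$
The $n$th mode of $F$ contributes $\Phi'(1+\cos2\lambda_nk)$ to $-F\eta''$. All other terms of $F\eta''$, and all terms of $J\eta''$, oscillate with frequencies at least $\lambda_n/2$. One integration by parts gives
$$|\eta|+|\eta'|+|F_\eta-\Phi|+|J_\eta|\le CMh^{-3}\tau\,1_{I^c}.$$

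Multiply (14) by $\phi$ and average in time. The flux is $-\phi\Phi(u)b$, up to a term $e_2$. The term $\partial_t\langle\phi\eta(u)\rangle_\tau$ has mass at most $2\tau^{-1}\|\phi\eta(u)\|_{L^1}$. It is included in $\kappa$, together with the source, the terms containing derivatives of $\phi$, and the term containing $\mathcal M$.

For $\operatorname{curl}_{ij}$, take $n$ in the class $(i,j)$. The flux is then $\phi\Phi(u)(H_j\mathbf e_i-H_i\mathbf e_j)$, up to a term $e_2$. ∎

For $r\ge2$ and $U\in(0,1]$, define on $\mathbb R^d$
$$\|Y\|_{r,U}=\inf\{\|Y_1\|_{L^r}+U^{\frac1r-\frac12}\|Y_2\|_{L^2}:\ Y=Y_1+Y_2\},\qquad [Y]=\int\|Y(t)\|_{r,U}\,{\rm d}t .$$
This norm is translation invariant and monotone in $|Y|$, and $\mathcal R$ is bounded for it uniformly in $U$. For $r=2$ it is the $L^2$ norm. Larger values of $r$ are needed in Section 5.

**Lemma 4.3 (Estimates on translates).** *There are $\beta>0$ and $C_0$, depending only on $d$ and $p$, with the following property. Let $\Gamma\ge1$ bound $\|\phi\|_{C^1}$, $\operatorname{diam}K$, $\mathcal M(K\times[0,1])$, $\||v|+|\Xi|\|_{L^2(K)}$ and $\|H\|_{L^p(K)}$. For small $\ell$ and $\exp(-\ell^{-1/20})\le\tau\le\ell$, set*
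$$\mathcal E=[\phi W-\langle\phi W\rangle_\tau]+\frac{[\phi H]}{|\log\ell|}+U^{-1/2}\Gamma^{C_0}\ell^\beta .$$
*Let $\phi=1$ within distance $2\ell$ of a set $D$. Then, for $|y|\le\ell$ and $|\sigma|\le\ell^2$,*

$$[(\phi W)(\cdot+y,\cdot)-\phi W]\le C_r\mathcal E\qquad\text{and}\qquad[1_D\mathsf e]\le C_r\mathcal E,\tag{16}$$

*where $\mathsf e$ compares the states at $(x,t)$ and $(x,t+\sigma)$.*

*Proof.* Apply Lemma 4.2 with $\Psi=1$, $I=\emptyset$ and $h=\ell^{1/20}$. Then $[\mathcal R\langle e_1\rangle_\tau]\le C_r[\phi H]/|\log\ell|$. Set
$$Y=\langle\phi W\rangle_\tau-\mathcal R\langle e_1\rangle_\tau=\mathcal I\kappa+\mathcal R\langle e_2\rangle_\tau .$$
The first expression bounds $Y$ in $L^1_tL^p_x$ by a power of $\Gamma$. The kernel of $\mathcal I$ differs from its translate by $y$ by at most $C|y|^{1/2}$ in $L^s(\mathbb R^d)$. The second expression thus gives
$$\|Y(\cdot+y,\cdot)-Y\|_{L^1_tL^s_x}\le C\Gamma^{C_0}\ell^{3/10}.$$
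Interpolation gives the bound $C\Gamma^{C_0}\ell^\beta$ in $L^1_tL^2_x$, and the first estimate follows.

For the second, let $N$ be the mollification in space, at radius $\ell$, of $\phi\Theta^h(u)$. By (14), $\partial_tN$ has mass at most $C\Gamma^{C_0}h^{-2}\ell^{-1}$. Hence $\|N'-N\|_{L^1}\le C\Gamma^{C_0}h^{-2}\ell$. As $N$ is bounded, Hölder's inequality gives $\|1_D|N'-N||H|\|_{L^2}\le C\Gamma^{C_0}\ell^\beta$, after adjusting $\beta$ and $C_0$.

On $D$ we have
$$\mathsf e\le|\Theta(u)-N||H|+|\Theta(u')-N'||H'|+|N'-N||H|.$$
The first two terms are controlled by (8) and the first estimate, because
$$|\Theta(u)(x)-\Theta(u)(x+y)|\,|H(x)|\le C|W(x)-W(x+y)|.\qquad∎$$

*Proof of Theorem 4.1.* **Step 1: a uniform modulus.** Extend $W_\nu$ by zero, and set
$$\varpi(\tau)=\sup_{|\sigma|\le\tau}\|W_\nu(\cdot,\cdot+\sigma)-W_\nu\|_{L^1_tL^2_x},\qquad L_\nu=\sup_{\tau\le1/2}\varpi(\tau)|\log\tau|.$$
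For fixed $\nu$, $u_\nu\in H^{1/2}(0,T;L^2)$. By (8), (13) and the $L^p$ bound, $L_\nu$ is therefore finite.

Use Lemma 4.3 with $r=2$ and $U=1$. Let $\rho=\ell^{\beta'}$ with $\beta'>0$ small. Take $\phi=1$ at distance at least $\rho$ from $\partial\Omega_T$, and $\phi=0$ at distance less than $\rho/2$. By (14) with $\eta=k^2$, we may take $\Gamma=C\rho^{-2}$. The boundary layer contributes $C\rho^{1/2-1/p}$ to the $L^2$ norms. So (13) and (16) give
$$\varpi(\ell^2)\le C_1\varpi(\tau)+C/|\log\ell|\qquad\text{for }\exp(-\ell^{-1/20})\le\tau\le\ell,$$
with $C_1\ge1$. The choice $\tau=\ell^{4C_1}$ is allowed for small $\ell$, and gives $L_\nu\le\frac12L_\nu+C$.

Thus $L_\nu\le C$. Using the first estimate in (16), we conclude that any space-time translation of size at most $\ell$ changes $W_\nu$ by at most $C/|\log\ell|$ in $L^1$.

**Step 2: the limit.** By Kolmogorov's theorem and the $L^p$ bound, a subsequence of $W_\nu$ converges in $L^2$ and a.e. In particular, $u_\nu$ converges a.e. on $\{H\ne0\}$, and $b_\nu$ and $R_\nu$ converge strongly.

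If $a\ne0$, then $v_\nu=(b_\nu+\gamma)/a$ converges strongly. If $a=0$, then $H=-\mu_0\gamma\ne0$ and $u_\nu$ converges strongly. In both cases, all products pass to the limit. The viscous terms tend to zero by Green's formula, since $0\le u_\nu\le1$. This proves (3), (9) and (14).

Let $W^n$ be the space-time mollification of $W$ at radius $1/\lambda_n$. Step 1 shows that $\sum_n2^{n/2}|W-W^n|\in L^1$. Also $|\nabla W^n|\le C\lambda_n^{d+2}$. Taking the largest $n$ with $\lambda_n^{d+3}|\xi-\xi'|\le1$ gives (15).

**Step 3: continuity in time.** By (14), $t\mapsto\int\psi\,\eta(u)\,{\rm d}x$ has locally bounded variation for $\psi\in C_c^\infty(\Omega)$ and $\eta=k$ or $k^2$. The first two moments of $\mathcal Y$ are therefore weakly continuous on a set $\mathcal T$ of full measure. We may assume that all the identities in space hold at each time of $\mathcal T$.

Let $t\to\bar t$ in $\mathcal T$. On $\{H(\bar t)\ne0\}$ the limit measure is a Dirac mass, so $\Theta(u)(t)\to\Theta(u)(\bar t)$ in measure there. By (13), $W(t)\to W(\bar t)$ in $L^2$, and $b$ and $R$ converge as well. If $a\ne0$, so does $v$. If $a=0$, then $u(t)\to u(\bar t)$ in $L^2$, and $v$ converges by Darcy's law. ∎

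## 5 Partial continuity

Outside the mixing zone $\mathcal S=\{0<u<1,\ H\ne0\}$, the limit already satisfies $m=uv$ and $u(1-u)b=0$.

**Theorem 5.1 (Continuity in the mixing zone).** *For a.e. $(\bar x,\bar t)\in\mathcal S$ and every $l>0$, the inequality $|u-u(\bar x,\bar t)|\le4l$ holds a.e. in a neighbourhood of $(\bar x,\bar t)$.*

We need three elliptic lemmas. In them, $A(x)$ is measurable with values in $\mathbb A([0,1])$, and $\bar A$ is a constant matrix in this set. Note that $\operatorname{div}(\bar A\nabla\cdot)$ is a multiple of the Laplacian.

In the first two lemmas, $H\in L^2$ is a gradient and $\operatorname{div}(AH)=c_0$ is constant. Let $H_B$ be the mean of $H$ on a ball $B$ of radius $\rho$. We call $H$ *$\varepsilon$-flat on $B$* if $H_B\ne0$ and
$$\frac1{|B|}\int_B|H-H_B|^2\le\varepsilon^2|H_B|^2,\qquad \rho|c_0|\le\varepsilon^2|H_B| .$$

**Lemma 5.2 (Propagation of flatness).** *There is $\theta\in(0,\frac14)$ such that, for every small $\varepsilon$, there is $\omega>0$ with the following property. If $H$ is $\varepsilon$-flat on $B$ and $\int_B|A-\bar A|\le\omega|B|$, then $H$ is $\varepsilon$-flat on the concentric ball $\theta B$, and $|H_{\theta B}-H_B|\le\theta^{-d/2}\varepsilon|H_B|$.*

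*Proof.* Normalise so that $B=B_1$ and $|H_B|=1$. Let $w_0$ be harmonic in $B_{1/2}$, with the boundary values of a potential of $H$. By Meyers' interior estimate, for some $c>0$,
$$\|H-\nabla w_0\|_{L^2(B_{1/2})}\le C\|(A-\bar A)H\|_{L^2(B_{1/2})}+C|c_0|\le C(\omega^c+\varepsilon^2).$$
The quadratic mean oscillation of $H$ on $B_\theta$ is thus at most $C\theta\varepsilon+C\theta^{-d/2}(\omega^c+\varepsilon^2)$. This is at most $\varepsilon/2$ if $\theta$, $\varepsilon$ and $\omega$ are chosen small in that order. The bound on the means is the Cauchy–Schwarz inequality. ∎

The next lemma is in the spirit of the size estimates for inclusions in [16].

**Lemma 5.3 (Size of an inclusion).** *For $\vartheta\in(0,1)$ and small enough $\varepsilon$, there is $\omega>0$ with the following property. Let $H$ be $\varepsilon$-flat on $B_1$ with $|H_{B_1}|=1$. Let $|A-\bar A|\le\omega$ outside a set $S\subset B_1$ with $|S|\le\omega$. Then*
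$$|(S\cup\{H=0\})\cap B_{1/2}|\le C\|1_SH\|_{L^s}^{s(1-\vartheta)} .$$

*Proof.* Let $A^*=\bar A$ on $S$ and $A^*=A$ elsewhere. Let $H^*\in H+\nabla H^1_0(B_1)$ solve $\operatorname{div}(A^*H^*)=c_0$. Since $A^*$ is a small perturbation of $\bar A$,
$$\|H^*-H\|_{L^r}\le C\|1_SH\|_{L^r}\quad\text{for }r=s\text{ and }r=2.$$
If $\omega\le\varepsilon^2$, the case $r=2$ shows that $H^*$ is $C\varepsilon$-flat on $B(x,\frac14)$ for all $x\in B_{3/4}$. Iterating Lemma 5.2, we get
$$\int_{D}|H^*-H^*_D|\le C\varepsilon|D||H^*_D|$$
for all dyadic cubes $D\subset B_{3/4}$ below a fixed size.

In such a cube, the maximal dyadic subcubes $D'$ with $|H^*_{D'}|\le\frac12|H^*_D|$ have total measure at most $C\varepsilon|D|$. By maximality, they satisfy $|H^*_{D'}|\ge\frac14|H^*_D|$. Iteration gives
$$|\{|H^*|<4^{-n}|H^*_D|\}\cap D|\le(C\varepsilon)^n|D|.$$
For small $\varepsilon$, therefore, $|\{|H^*|<\lambda\}\cap B_{1/2}|\le C\lambda^{s/\vartheta}$ for all $\lambda>0$.

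On $S\cup\{H=0\}$ we have $|H^*|\le|H^*-H|+1_S|H|$. The measure to be estimated is thus at most $C\lambda^{s/\vartheta}+C\lambda^{-s}\|1_SH\|_{L^s}^s$. Let $\lambda$ decrease to $\|1_SH\|_{L^s}^\vartheta$. ∎

**Lemma 5.4 (Higher integrability up to a small set).** *For $r>2$ there is $\omega>0$ with the following property. Let $|A-\bar A|\le\omega$ outside a set $S$ with $|S|\le2U$, and let $\operatorname{div}(A\nabla w+e)=c_0$ in $B_1$. Then*
$$\|1_{B_{1/2}}\nabla w\|_{r,U}\le C_r\big(\|1_{B_1}e\|_{r,U}+\|\nabla w\|_{L^2(B_1)}+|c_0|\big).$$

*Proof.* All functions are restricted to $B_1$. Let $2\le r_1\le r_2\le r$.

First let $w\in H^1_0(B_1)$ and $c_0=0$. Write $e=e_1+e_2$, and let $w_1\in H^1_0$ solve $\operatorname{div}(A^*\nabla w_1+e_1)=0$, with $A^*$ as above. Then $\|\nabla w_1\|_{L^{r_2}}\le C\|e_1\|_{L^{r_2}}$, and
$$\|\nabla(w-w_1)\|_{L^2}\le C\|e_2\|_{L^2}+CU^{\frac12-\frac1{r_2}}\|\nabla w_1\|_{L^{r_2}}.$$
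Hence $\|\nabla w\|_{r_2,U}\le C\|e\|_{r_2,U}$.

In general, apply this to $\chi(w-w_B)$, where $\chi$ is a cutoff in a ball $B\subset B_1$. The new datum is $\chi e$, plus terms bounded by $CI_1(1_B(|\nabla w|+|e|+|c_0|))$. Here $I_1$ is convolution with $|x|^{1-d}$.

If $\frac1{r_1}-\frac1{r_2}\le\frac1{2d}$, then $\|I_1Y\|_{r_2,U}\le C\|Y\|_{r_1,U}$. Indeed, $I_1$ maps $L^{r_1}$ to $L^{r_2}$ and $L^2$ to $L^{r_3}$, where $\frac12-\frac1{r_3}=\frac1{r_1}-\frac1{r_2}$. Moreover, splitting $Y$ at height $U^{-1/r_3}\|Y\|_{L^{r_3}}$ gives
$$\|Y\|_{r_2,U}\le2U^{\frac1{r_2}-\frac1{r_3}}\|Y\|_{L^{r_3}} .$$
Starting from $r_1=2$, we reach $r$ in finitely many steps on decreasing balls. ∎

*Proof of Theorem 5.1.* **Step 1: rescaling.** If $a=0$, then $\Delta P=\gamma\cdot\nabla u-\mu_0q$. In that case $v(t)$ is bounded in ${\rm BMO}_{\rm loc}$, and thus in every $L^n_{\rm loc}$, uniformly in $t$.

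Let $(\bar x,\bar t)\in\mathcal S$, with $\bar x\in\Omega'$, be a Lebesgue point of $W$ in $L^p$, of $\mathcal G$, and, if $a=0$, of all the functions $|v|^n$, $n\in\mathbb N$. Denote by $\bar u$ and $\bar H$ the values at this point, and let $\bar A=\mathbb A(\bar u)$. We take $A=\mathbb A(u)$ where $H\ne0$, and $A=\bar A$ elsewhere.

Let $v_*=\gamma/a$ if $a\ne0$, and $v_*=0$ otherwise. Evaluate all fields at $(\bar x+\varrho x+\varrho tv_*,\bar t+\varrho t)$, for $(x,t)\in B_2\times(-2,2)$, and write $v$ for $v-v_*$. Then $|v|\le C|H|$ if $a\ne0$. Identity (14) persists, with a rescaled $\mathcal M$ and with the well rates multiplied by $\varrho$.

As $\varrho\to0$, $W$ tends to its value at $(\bar x,\bar t)$ in $L^p$. On $B_{3/2}\times(-1,1)$, the mass of $\mathcal M$ stays bounded, by (14) with $\eta=k^2$. On the same set, (15) and interpolation give, after decreasing $\beta\le1$,

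$$\|W(\cdot,\cdot+\sigma)-W\|_{L^2}\le C\big|\log|\sigma|\big|^{-\beta}.\tag{17}$$

We now fix the parameters, in the following order.

- Set $\alpha=1/(4d)$ and $r=2/(\alpha\beta)$.
- Choose $\vartheta$ with $(1+\frac1r)(1-\vartheta)\ge1+\frac1{2r}$.
- Choose $\varepsilon$ and $\omega$ suitable for Lemmas 5.2–5.4.
- Decrease $l$ so that $[\bar u-4l,\bar u+4l]\subset(0,1)$ and $|\mathbb A-\bar A|\le\omega/2$ on this interval.

Below, $C$ may depend on these choices and on the point, but not on $\varrho$, $y$ or $j$.

Call $t\in(-1,-\frac12)$ *good* if, for all $y\in B_{1/2}$, $H(t)$ is $\varepsilon$-flat on $B(y,\theta)$ with mean of modulus at least $|\bar H|/2$. For small $\varrho$, the good times have measure at least $\frac14$. Choose $-1=t_0<t_1<\dots<-\frac12$ so that the good times in $(t_j,t_{j+1})$ have measure $2^{-j-3}$.

Fix $y\in B_{1/2}$ and set
$$B^j=B(y,\theta^j),\qquad \mathcal C_j=B^j\times(t_j,\tfrac12+2^{-j-1}),\qquad l_j(t)=l(3+t-2^{-j}).$$
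Let $\Sigma_j=\{(x,t,k):(x,t)\in\mathcal C_j,\ |k-\bar u|>l_j(t)\}$ and $\chi_j=1_{\Sigma_j}(x,t,u)$. The quantities
$$U_j=\operatorname*{ess\,sup}_t\int\chi_j\,{\rm d}x,\qquad V_j=\iint\chi_j(|v|+|H|),\qquad X_j=U_j+V_j+\mathcal M(\Sigma_j)$$
are non-increasing in $j$.

**Step 2: energy inequality.** Take $\eta=((|k-\bar u|-l_j(t))^+)^3$ and $k_0=\bar u$ in (14). For small $\varrho$, we have $S_\eta\le(C\varrho-l)|\eta'|\le0$. Using a cutoff between $B^{j+1}$ and $B^j$, we get, for a.e. $t_*\in(t_j,t_{j+1})$,

$$X_{j+1}\le C^{j+1}\Big(\int\chi_j(x,t_*)\,{\rm d}x+V_j\Big).\tag{18}$$

Since $\iint\chi_0\to0$, it follows that $X_1\to0$ as $\varrho\to0$, uniformly in $y$.

In Steps 3–5 we prove that, for a small fixed $\omega_1>0$ and all $j\ge1$,

$$X_i\le\omega_1\theta^{d(i+5)}\ \text{ for }1\le i\le j\quad\Longrightarrow\quad X_{j+7}\le C^jX_j^{1+\frac1{2r}}.\tag{19}$$

Set $U=X_j$, which we may assume positive, and $\ell=\exp(-U^{-\alpha})$. We may also assume that $\ell\le C^{-j}$ for a large fixed $C$. Otherwise $U^{-\alpha}\le Cj$, and (19) follows from monotonicity.

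**Step 3: time translates.** At a.e. time of $\mathcal C_j$, we have $|A-\bar A|\le\omega$ in $B^j$ outside a set of measure at most $U$. Lemma 5.4, rescaled to $B^j$, gives $[1_{\mathcal C_{j+1}}H]\le C^j$.

Apply Lemma 4.3 with $\phi$ supported in $\mathcal C_{j+1}$ and equal to $1$ on $\mathcal C_{j+2}$, with $D=\mathcal C_{j+3}$, and with $\tau=\exp(-\ell^{-1/20})$. By (17),
$$\mathcal E\le C^j\big(U^{-1/2}\ell^{\beta/20}+|\log\ell|^{-1}\big)\le C^jU^\alpha .$$

By (12), Lemma 5.4 also applies to $H'-H$ on $B^{j+3}$, with coefficient $\tilde A$, with $c_0=0$ and with $|e|\le C\mathsf e$. We bound its $L^2$ term by (17). This yields

$$[1_{\mathcal C_{j+4}}(W(\cdot,\cdot+\sigma)-W)]\le C^jU^{\alpha\beta}=C^jU^{2/r}\qquad\text{for }|\sigma|\le\ell^2.\tag{20}$$

**Step 4: gain of integrability.** Cut the time interval of $\mathcal C_{j+5}$ into at most $C^j$ pieces of length at most $2^{-j-8}$. For each piece, choose $\phi$, $\Psi$ and $I$ as in Lemma 4.2, with $M\le C^j$ and $K\times I^c\subset\Sigma_{j+4}$, so that $\phi\Psi=1$ on the corresponding part of $\Sigma_{j+5}$. Let $Y=\phi\Psi(u)H$, and now take $\tau=\ell^2$.

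For $|\sigma|\le\tau$ we have $|Y'-Y|\le C^j(|W'-W|+\tau|H|)$. At each time, this difference is supported in a set $S$ of measure at most $2U$. Hölder's inequality gives $\|1_SN\|_{L^s}\le CU^{1/s-1/r}\|N\|_{r,U}$ for any $N$. Hence, by (20),
$$\|Y-\langle Y\rangle_\tau\|_{L^1_tL^s_x}\le C^jU^{\frac1s+\frac1r}.$$

The kernel of $\mathcal I$ belongs to $L^s_{\rm loc}$, so Lemma 4.2 gives
$$\|\langle Y\rangle_\tau\|_{L^1_tL^s_x}\le C^jh^{-3}(U|\log\tau|+\tau)+\frac{C}{|\log h|}\|Y\|_{L^1_tL^s_x}.$$
We fix $h$ small, independently of $j$, and absorb the last term. Note that $U|\log\tau|=2U^{1/s+\alpha}$ and $\alpha\ge1/r$. Summing over the pieces,

$$Z:=\|\chi_{j+5}H\|_{L^1_tL^s_x}\le C^jU^{\frac1s+\frac1r}.\tag{21}$$

**Step 5: proof of (19).** By (21), $\iint\chi_{j+5}|H|\le U^{1-1/s}Z\le C^jU^{1+1/r}$. If $a\ne0$, the same bound holds for $V_{j+5}$. If $a=0$, then $|H|$ is a positive constant and $v$ is bounded in $L^{1/\vartheta}$. In both cases,
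$$V_{j+5}\le C^jU^{1+\frac1{2r}}.$$

Choose a good time $t_*\in(t_{j+6},t_{j+7})$, outside the relevant null sets, with $\|\chi_{j+5}H(t_*)\|_{L^s}\le C^jZ$. The hypothesis of (19) gives $\int_{B^i}|A(\cdot,t_*)-\bar A|\le\omega|B^i|$ for $1\le i\le j+5$. By Lemma 5.2, $H(t_*)$ is $\varepsilon$-flat on $B^{j+5}$, with mean of modulus at least $C^{-j}$.

Apply Lemma 5.3 on this ball, with $S=\{\chi_{j+5}H(t_*)\ne0\}$. It gives
$$\int\chi_{j+6}(x,t_*)\,{\rm d}x\le C^jZ^{s(1-\vartheta)}\le C^jU^{1+\frac1{2r}}.$$
Now (19) follows from (18).

**Step 6: conclusion.** Fix $L\ge\theta^{-7(d+1)}$ with $L^{1/(2r)}\ge C^7$. If $X_1$ is small enough, (19) gives $X_{1+7i}\le X_1L^{-i}$ by induction. So, for small $\varrho$, $\theta^{-dj}U_j\to0$ for every $y\in B_{1/2}$. By Lebesgue's differentiation theorem, $\mathcal Y$ is supported in $[\bar u-4l,\bar u+4l]$ a.e. in $B_{1/2}\times(-\frac12,\frac12)$. ∎

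## 6 Proof of the existence theorem

We return to the original variables, and modify $z$ locally so that Lemma 2.3 applies.

**Lemma 6.1 (Local regularisation).** *Almost every point of $\mathcal S$ has a neighbourhood $\mathcal N\subset\Omega'\times(0,T)$ with the following property. For every space-time ball $\mathcal B\subset\mathcal N$, there is a solution $z^\sharp$ of (3), equal to $z$ outside $\mathcal B$ and arbitrarily close to $z$ in $L^2$, whose restriction to a subset of $\mathcal B$ of full measure is continuous with values in $\mathcal U$.*

*Proof.* **Step 1: averages belong to $\mathcal U$.** Let $(\bar x,\bar t)$ satisfy Theorem 5.1, with $\bar x\in\Omega'$ and $\bar t\in\mathcal T$. Assume also that $\bar x$ is a Lebesgue point of $H(\bar t)$ in $L^2$. Let $\varepsilon$ be small, and let $l$ be small depending on $\varepsilon$.

By the continuity of $H$ on $\mathcal T$, there is a small $\rho_0$ such that $H(t)$ is $\varepsilon$-flat on $B(x,\rho_0)$ for all $(x,t)$ in a neighbourhood $\mathcal N$ with $t\in\mathcal T$. We may assume that $|u-\bar u|\le4l$ a.e. on these balls. Iterating Lemma 5.2, we obtain, for $\rho\le\rho_0$ and $B=B(x,\rho)$,
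$$\frac1{|B|}\int_B|H-H_B|\le C\varepsilon|H_B|,\qquad |H_B|\ge c\rho^{1/8},\qquad\frac1{|B|}\int_B|z|\le c^{-1}\rho^{-1/8}.$$
Here $c>0$ may depend on $\mathcal N$. If $a=0$, the last estimate comes from the BMO bound on $v$.

Let $\hat z$ be the average of $z(t)$ against a probability density supported in $B$ and bounded by $C/|B|$. Then
$$|\widehat{uv}-\hat u\hat v|\le\frac{Cl}{|B|}\int_B|v-v_B|\le Cl|H_B|.$$
For the second inequality we used $v=(b+\gamma)/a$ if $a\ne0$, and the BMO bound if $a=0$.

Consider the state satisfying (9) with concentration $\bar u$ and field $H_B$. Its vectors $R$ and $b$ differ from $\hat m-\hat u\hat v$ and $a\hat v-\gamma$ by an arbitrarily small multiple of $|H_B|$, if $\varepsilon$ and $l$ are small. By (4) and (11), $\hat z\in\mathcal U$. This remains true after any perturbation smaller than a fixed multiple of $|H_B|/(1+|\hat v|)$. Hence

$$\operatorname{dist}(\hat z,\mathcal U^c)\ge c'\rho^{1/4}.\tag{22}$$

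**Step 2: mollification with a variable radius.** Let $\rho_j=2^{-j}$. Let $\varphi_j$ be the rescaling to radius $\rho_j$ of a radial mollifier in space, and $z^j=z*\varphi_j$. By Newton's theorem, $\varphi_j-\varphi_{j+1}=\Delta\psi_j$, where $\psi_j$ is smooth, supported in $B_{\rho_j}$, and $|\psi_j|+|\nabla\psi_j|\le C\rho_j^{1-d}$.

Set $y_j=z*\psi_j$. The data are constant near $\bar x$, so (6) gives $\mathcal Py_j=z^j-z^{j+1}$. The functions $y_j$ and $\nabla y_j$ are bounded by $C\rho_j^{7/8}$. By (3), so is the time derivative of the first component of $y_j$.

For $j\ge j_0$, choose cutoffs $\phi_j\in C_c^\infty(\mathcal B)$ increasing to $1_{\mathcal B}$, with $\phi_{j+1}=1$ near $\operatorname{supp}\phi_j$ and $\|\phi_j\|_{C^2}\le C\rho_j^{-1/4}$. Then
$$\mathcal P(\phi_jy_j)=\phi_j(z^j-z^{j+1})+r_j,\qquad|r_j|\le C\rho_j^{5/8},\qquad\operatorname{supp}r_j\subset\operatorname{supp}\nabla_{x,t}\phi_j .$$

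Define $z^\sharp=z+\sum_{j\ge j_0}\mathcal P(\phi_jy_j)$. Summation by parts shows that the partial sums are dominated by a multiple of $1$ plus the maximal function of $z$. They therefore converge in $L^2$, and $z^\sharp$ solves (3). For the same reason, $z^\sharp\to z$ in $L^2$ as $j_0\to\infty$.

At a point of $\mathcal B$, let $j$ be the least index such that this point belongs to $\operatorname{supp}\phi_j$. There,
$$z^\sharp=\phi_jz^j+(1-\phi_j)z^{j+1}+r_j .$$
By (22), this belongs to $\mathcal U$ if $j_0$ is large.

Locally in $\mathcal B$, $z^\sharp$ is a finite combination, with smooth coefficients, of constants and of convolutions of $z(t)$ with test functions. By Theorem 4.1, it is continuous on $\{t\in\mathcal T\}$. ∎

*Proof of Theorem 2.1.* By Vitali's theorem, $\mathcal S$ is covered up to a null set by disjoint balls $\mathcal B_i$ to which Lemma 6.1 applies. Choose the corresponding $z_i^\sharp$ with $\|z^\sharp_i-z\|_{L^2}\le2^{-i}$.

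The function $z+\sum_i(z_i^\sharp-z)$ satisfies the assumptions of Lemma 2.3 with $O=\bigcup_i\mathcal B_i$. The resulting weak solution has $u\in\{0,1\}$ a.e. in $O$. Outside $O$ it coincides with $z$, for which $u(1-u)(av-\gamma)=0$ a.e. ∎

## 7 Conclusion

The coupling of linear advection with Darcy's law has global weak solutions, within the physical bounds, for all measurable initial concentrations and all viscosity ratios. The key tool is the lacunary flux. It is small enough to be reproduced by oscillations of the two fluids, and rough enough to force compactness and partial continuity.

We claim neither that these solutions are unique, which fails in general [7, 22], nor that they are limits of vanishing diffusion or of standard schemes. Selection criteria, convergent discretisations and heterogeneous media are not addressed here.

## References

1. K. Astala, T. Iwaniec, G. Martin. *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*. Princeton University Press, 2009.
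2. L. Caffarelli, A. Vasseur. Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation. *Ann. of Math.* 171, 2010.
3. Á. Castro, D. Córdoba, D. Faraco. Mixing solutions for the Muskat problem. *Invent. Math.* 226, 2021.
4. Á. Castro, D. Faraco, F. Mengual. Localized mixing zone for Muskat bubbles and turned interfaces. *Ann. PDE* 8, 2022.
5. Z. Chen, R. Ewing. Mathematical analysis for reservoir models. *SIAM J. Math. Anal.* 30, 1999.
6. P. Constantin, D. Córdoba, F. Gancedo, R. M. Strain. On the global existence for the Muskat problem. *J. Eur. Math. Soc.* 15, 2013.
7. D. Córdoba, D. Faraco, F. Gancedo. Lack of uniqueness for weak solutions of the incompressible porous media equation. *Arch. Ration. Mech. Anal.* 200, 2011.
8. C. De Lellis, L. Székelyhidi Jr. The Euler equations as a differential inclusion. *Ann. of Math.* 170, 2009.
9. J. Droniou, R. Eymard, T. Gallouët, R. Herbin. The gradient discretisation method for linear advection problems. arXiv:1903.12415, 2019.
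10. J. Droniou, K. S. Talbot. Analysis of miscible displacement through porous media with vanishing molecular diffusion and singular wells. *Ann. Inst. H. Poincaré C* 35, 2018.
11. C. Elbar. Global existence for a system without self-diffusion and different mobilities. arXiv:2604.14775, 2026.
12. R. Eymard, T. Gallouët, R. Herbin. Finite volume methods. *Handbook of Numerical Analysis* VII, 2000; arXiv:2610.19748.
13. X. Feng. On existence and uniqueness results for a coupled system modeling miscible displacement in porous media. *J. Math. Anal. Appl.* 194, 1995.
14. T. Gallouët, A. Monier. On the regularity of solutions to elliptic equations. *Rend. Mat. Appl.* 19, 1999.
15. P. Isett, V. Vicol. Hölder continuous solutions of active scalar equations. *Ann. PDE* 1, 2015.
16. H. Kang, J. K. Seo, D. Sheen. The inverse conductivity problem with one measurement: stability and estimation of size. *SIAM J. Math. Anal.* 28, 1997.
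17. P.-L. Lions, B. Perthame, E. Tadmor. A kinetic formulation of multidimensional scalar conservation laws and related equations. *J. Amer. Math. Soc.* 7, 1994.
18. F. Mengual. H-principle for the 2-dimensional incompressible porous media equation with viscosity jump. *Anal. PDE* 15, 2022.
19. N. G. Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. *Ann. Scuola Norm. Sup. Pisa* 17, 1963.
20. F. Otto. Evolution of microstructure in unstable porous media flow: a relaxational approach. *Comm. Pure Appl. Math.* 52, 1999.
21. L. Silvestre. Oscillation properties of scalar conservation laws. *Comm. Pure Appl. Math.* 72, 2019.
22. L. Székelyhidi Jr. Relaxation of the incompressible porous media equation. *Ann. Sci. Éc. Norm. Supér.* 45, 2012.
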